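\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ct}{\mathcal T}
\newcommand{\cm}{\mathcal M}
\newcommand{\bx}{\mathbf x}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\ep}{\varepsilon}
\newcommand{\Act}{\mathrm{Act}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\head}[1]{\vskip 3mm\noindent{\bf #1}\par\nobreak\vskip 1mm}

\title[Mixing flows on the two-torus with prescribed centralizer]{Mixing flows on the two-torus with prescribed centralizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

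\begin{abstract}
Every locally compact second countable group, and the centralizer of every measure-preserving automorphism of $[0,1]$, is the essential centralizer of a mixing $C^\infty$ area-preserving flow on $\T^2$ with one fixed point. The flows are special flows over an irrational rotation, and their ergodic joinings are determined. It follows that the isomorphism problem for smooth flows on $\T^2$ has the same Borel complexity as the isomorphism problem for all ergodic automorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section*{\bf Introduction}

\head{Flows and special flows}

All flows below preserve a probability measure on a standard Borel space, and maps between them are considered modulo null sets. By a \emph{smooth flow} we mean the flow of a $C^\infty$ vector field on $\T^2=\R^2/\Z^2$ which preserves Lebesgue measure.

Let $R_\alpha x=x+\alpha$ be an irrational rotation of $\T$ and let $f\in L^1(\T)$ be positive. The \emph{special flow} $R_\alpha^f$ moves the points of $\{(x,t):0\le t<f(x)\}$ upwards at unit speed, with $(x,f(x))$ glued to $(R_\alpha x,0)$. Ergodic smooth flows are usually studied through such representations, in which fixed points appear as singularities of $f$.

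\head{Centralizer and liftable centralizer}

The automorphisms commuting with a flow $\ct=(T_t)_{t\in\R}$ form a Polish group, the \emph{centralizer} $C(\ct)$. Its quotient by $\{T_t:t\in\R\}$ is the \emph{essential centralizer}. For $R_\alpha^f$, each measurable solution $g$ of
\[
f(x+\beta)-f(x)=g(x+\alpha)-g(x)
\]
produces an element of the centralizer. Conze and Lema\'nczyk \cite{CL} call these elements \emph{liftable}. They showed that the liftable elements form an Abelian group modulo the flow, and found rigid flows under step functions for which this group is trivial. They asked whether the liftable elements exhaust the centralizer when $f$ is regular.

\head{Centralizer of smooth flows}

The known results suggest that a smooth flow has few measurable symmetries. An ergodic smooth flow without fixed points is not mixing and has simple spectrum \cite[Chapter~16]{CFS}. Its centralizer is therefore Abelian, although the spectrum can be exotic \cite{GP}. Flows with singularities often have a form of Ratner's property which makes the essential centralizer at most countable \cite{KL}. Some of them have minimal self-joinings, hence a trivial essential centralizer: see \cite{FL}, and \cite{Zh} for typical Arnold flows. We know of no earlier example of an ergodic smooth flow on $\T^2$ with a non-Abelian centralizer.

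\head{The isomorphism problem}

Von Neumann \cite{vN} introduced special flows over rotations in the paper where he asked for a classification of ergodic systems. Ergodic automorphisms cannot be classified by countable structures \cite{Hj,FW1}, and their isomorphism relation is not Borel \cite{FRW}. Foreman and Weiss \cite{FW3} proved that it is still not Borel for area-preserving $C^\infty$ diffeomorphisms of $\T^2$, using a functor from odometer-based systems to circular systems \cite{FW2}. This was extended to weakly mixing diffeomorphisms by Kunde \cite{Ku} and to mixing diffeomorphisms of zero entropy by Gerber and Kunde \cite{GK}. These constructions do not give flows on surfaces. Such flows are much more constrained, because their orbits cannot cross and their return maps are piecewise isometries.

\head{Main result}

We show that a single fixed point makes smooth flows as rich, in both respects, as arbitrary measure-preserving systems.

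Let $X=[0,1]$ with Lebesgue measure $\mu$. For a countable group $G$, let $\Act(G)$ be the Polish space of measure-preserving actions of $G$ on $(X,\mu)$, and let $C(S)$ be the centralizer of $S\in\Act(G)$. Neither the actions nor their joinings are assumed to be ergodic. Smooth flows carry the $C^\infty$ topology of their vector fields.

\begin{thm}\label{main}
Let $G$ be a countable amenable group. There is a Borel map $S\mapsto\ct^S$ from $\Act(G)$ to the smooth flows on $\T^2$ with the following properties.

1) Every $\ct^S$ is mixing.

2) Let $S,S'\in\Act(G)$.
\hfill\break
2a) Apart from the product measure, the ergodic joinings of $\ct^S$ and $\ct^{S'}$ are in one-to-one correspondence with the pairs $(t,\lambda)$, where $t\in\R$ and $\lambda$ is a joining of $S$ and $S'$. The joining given by $(t,\lambda)$ is the graph of a factor map (respectively, of an isomorphism) if and only if $\lambda$ is.
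\hfill\break
2b) The flows $\ct^S$ and $\ct^{S'}$ are isomorphic if and only if $S$ and $S'$ are. There is an isomorphism of topological groups
\[
C(\ct^S)\simeq\R\times C(S)
\]
which takes the flow onto $\R\times\{Id\}$.
\hfill\break
2c) The time-one maps have the same ergodic joinings as the flows.

3) Every $\ct^S$ has exactly one fixed point. It is isomorphic to a special flow over a rotation which does not depend on $S$, under a roof function which is $C^\infty$ outside one point.
\end{thm}

\begin{cor}\label{groups}
Each of the following groups is the essential centralizer of a mixing smooth flow on $\T^2$ with one fixed point:

a) the centralizer of any automorphism of $(X,\mu)$, in particular the whole group $\Aut(X,\mu)$;

b) any locally compact second countable group.
\end{cor}

Recall that an equivalence relation $E$ is \emph{Borel reducible} to $E'$ if there is a Borel map $\phi$ such that $aEb$ holds exactly when $\phi(a)E'\phi(b)$ does.

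\begin{cor}\label{class}
Isomorphism of mixing smooth flows on $\T^2$ and isomorphism of ergodic automorphisms of $(X,\mu)$ are Borel reducible to each other. In particular, the first relation is not Borel and admits no classification by countable structures.
\end{cor}

Thus, for a smooth flow represented over a rotation, the essential centralizer can be a free group, $SL_2(\R)$ or $\Aut(X,\mu)$, while its liftable part is Abelian. The fixed point cannot be dispensed with, by the results of \cite{CFS} quoted above. In particular, we do not treat Question~4 of \cite{CL}, where the roof function is smooth everywhere.

The proof has two halves. We first build an abstract flow. It is a rank one flow whose towers are decorated with many independent points of $X$, called \emph{colors}. Each stage reads the colors of the next stage through all possible injections, after applying elements of $G$. Random spacers make the flow mixing and force a non-product ergodic joining to align the towers. An argument of de Finetti type then shows that the joining couples the colors one by one.

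The second half represents this flow over a rotation. The difficulty is that a rotation runs through the towers in one fixed order, whereas the order in the abstract flow depends on the colors. We therefore read the colors along a word which is invariant under all permutations, up to deleting few letters. Most of the possible orders then nearly contain one long common subsequence. The rotation follows this subsequence, and the time taken by the remaining terms is spent near the fixed point.

Several ingredients are classical. Random spacers are due to Ornstein \cite{Or}. Our dichotomy for joinings follows the pattern of the proofs of minimal self-joinings for mixing rank one systems \cite{Ru,Ki}. Matching words up to deletions is the basic tool of the theory of Kakutani equivalence \cite{ORW}. Recovering a fiber action from a skew product is familiar for Rokhlin cocycles \cite{LL}; see \cite{CV} for recent isomorphism theorems over rotations. Slowing down near a degenerate fixed point goes back to Kochergin \cite{Ko} and Katok \cite{Ka}.

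Section~\ref{prelim} contains reminders and the lemma on words. The abstract flows are defined in Section~\ref{constr}, and parts 1) and 2) are proved for them in Sections~\ref{mixing} and~\ref{joinings}. Section~\ref{special} gives their special representation and Section~\ref{smooth} their smooth model. The corollaries are proved in Section~\ref{cors}, with the help of the Appendix.

\section{\bf Preliminaries}\label{prelim}

\head{Reminders on continued fractions}

Let $\alpha=[0;a_1,a_2,\ldots]$. Set $q_{-1}=0$, $q_0=1$, $\theta_{-1}=1$, $\theta_0=\alpha$ and
\[
q_{k+1}=a_{k+1}q_k+q_{k-1},\qquad \theta_{k-1}=a_{k+1}\theta_k+\theta_{k+1}.
\]
Then $\frac12\le q_{k+1}\theta_k\le1$. At stage $k\ge0$ the circle is the union of two towers of intervals for $R_\alpha$ (we ignore endpoints). The \emph{large tower} has $q_k$ levels of length $\theta_{k-1}$, and the \emph{small tower} has $q_{k-1}$ levels of length $\theta_k$.

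The large tower has a coordinate $y_k\in[0,\theta_{k-1})$ which is isometric on each level and does not change as one moves up. It is cut into the \emph{columns} $\{i\theta_k\le y_k<(i+1)\theta_k\}$, $0\le i<a_{k+1}$, and a \emph{remainder} of width $\theta_{k+1}$. From bottom to top, the large tower of stage $k+1$ consists of the small tower of stage $k$ and of the columns $0,1,\ldots,a_{k+1}-1$. The remainder is the small tower of stage $k+1$. On column $i$ we have
\begin{equation}\label{yk}
y_{k+1}=(i+1)\theta_k-y_k.
\end{equation}

\head{Reminder on bounded differences}

Let $Z$ be a function of independent random variables, and suppose that changing the $i$-th variable changes $Z$ by at most $c_i$. Then \cite{McD}
\begin{equation}\label{mcd}
\mathbb P(|Z-\mathbb EZ|\ge t)\le2\exp\Big(-2t^2\Big/\sum_i c_i^2\Big).
\end{equation}

\head{A lemma on words}

\begin{lem}\label{words}
Let a group $\Sigma$ of order $n$ act on a finite alphabet $U$, and let $0<\ep<1$. There are words $\bu$ and $\bv$ such that all letters of $U$ occur equally often in $\bu$, $|\bv|\ge(1-\ep)|\bu|$, and $\sigma\bv$ is a subsequence of $\bu$ for every $\sigma\in\Sigma$. One can take $|\bu|=|U|(n^2m)^p$, with $m=\lceil2/\ep\rceil$ and $p=\lceil n\log(2n/\ep)\rceil$.
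\end{lem}

\begin{proof}
For two words of the same length, let $\bar f$ be the least proportion of letters which must be deleted from each of them to make them equal. Put $D(\bu)=\max_\sigma\bar f(\bu,\sigma\bu)$ and consider the concatenation
\[
\bu^*=\prod_{g\in\Sigma}\big(\bu\,(g\bu)\cdots(g^{n-1}\bu)\big)^m .
\]
Compare $\bu^*$ with $\sigma\bu^*$ factor by factor. For $g\neq\sigma$ we use
\[
\bar f(g^i\bu,\sigma g^i\bu)=\bar f(\bu,g^{-i}\sigma g^i\bu)\le D(\bu).
\]
For $g=\sigma$, the factor and its image become equal after deleting the first $\bu$ from the former and the last $\bu$ from the latter. Hence
\[
D(\bu^*)\le(1-1/n)D(\bu)+1/(n^2m).
\]
Start from a word containing each letter once and apply this operation $p$ times. In the resulting word $\bu$ all letters are equally frequent, and $D(\bu)\le(1-1/n)^p+1/(nm)\le\ep/n$. For each $\sigma$, deleting a proportion at most $\ep/n$ of $\bu$ leaves a subsequence of $\sigma^{-1}\bu$. Let $\bv$ be what is left after all these deletions.
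\end{proof}

\section{\bf The abstract flows and their invariant measures}\label{constr}

\head{Letters}

Put $\ep_k=2^{-k^2-5}$ for $k\ge0$. Choose finite sets $G_k\subset G$ containing the identity such that, with $D_0=\{1\}$ and $D_{k+1}=D_kG_k$, we have $|D_k|\le k+1$ and
\begin{equation}\label{folner}
\liminf_{k\to\infty}\ \max_{g'\in D_k\cup gD_k}\frac{|g'G_k\triangle G_k|}{|G_k|}=0\qquad\text{for every }g\in G.
\end{equation}
To do so, pick a F\o lner set which contains $1$ and is very invariant in terms of the current $D_k$. Keep $G_k=\{1\}$ until $k$ is large enough to use this set, and then repeat.

Let
\[
n_k=2^{k|D_k|},\qquad M_0=1,\qquad M_{k+1}=n_{k+1}M_k^2\ep_k^{-2}.
\]
A \emph{letter} of stage $k$ is a tuple $u=(\iota,g_1,\ldots,g_{M_k})$, where $\iota$ is an injection from $\{1,\ldots,M_k\}$ to $\{1,\ldots,M_{k+1}\}$ and $g_l\in G_k$. If $G$ acts on a set $Y$, the letter defines a map
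\[
u:Y^{M_{k+1}}\to Y^{M_k},\qquad (u\bx)(l)=g_l\,\bx(\iota(l)).
\]
The permutations $\sigma$ of $\{1,\ldots,M_{k+1}\}$ act on the set $U_k$ of letters by $\iota\mapsto\sigma\circ\iota$. Let $\bu_k$ and $\bv_k$ be the words given by Lemma~\ref{words} for this action and for $\ep=\ep_k$.

\head{Heights and spacers}

Put $K_k=\ep_k^{-2}$. Starting from a large number $h_0$, define
\begin{gather*}
V_k=\big\lceil\exp(3\sqrt{\log h_k})\big\rceil,\qquad
e_k=2\big\lceil\exp\exp\sqrt{\log h_k}\big\rceil,\qquad r_k=e_k/\ep_k,\\
L_k=V_k|\bu_k|,\quad N_k=V_k|\bv_k|,\quad B_k=(r_k+6e_k)h_k,\quad h_{k+1}=L_kB_k.
\end{gather*}
We take $h_0$ so large that $e_k\ge16$ and $2K_k\le\ep_kh_k$ for all $k$.

The numbers $K_k$, $M_{k+1}$, $n_{k+1}^{M_{k+1}}$, $|U_k|$ and $|\bu_k|$ are bounded by a fixed iterate of the exponential function evaluated at $k$. On the other hand, $\log\log h_{k+1}\ge\exp(\frac12\log\log h_k)$. So all these numbers are smaller than $\log\log h_k$ for large $k$. It follows that $\log h_{k+1}\sim\exp\sqrt{\log h_k}$, and hence
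\begin{equation}\label{growth}
V_k\ge(\log h_{k+1})^2\ \text{ for large }k,\qquad L_k/\ep_k=h_k^{o(1)}.
\end{equation}
The first property will give mixing and the second smoothness.

Repeating each letter of $\bu_k$ and of $\bv_k$ exactly $V_k$ times, we get words $(u_{k,j})_{0\le j<L_k}$ and $(v_{k,m})_{0\le m<N_k}$. For $0\le j<L_k$, let $c_{k,j}$ and $d_{k,j}$ be numbers in $[0,K_k]$, with $d_{k,j}$ depending only on $j$ modulo $V_k$. They will be chosen in Section~\ref{mixing}. Set
\[
b_k(j,i)=jB_k+3e_kh_k+c_{k,j}+i(h_k+d_{k,j}),\qquad 0\le i<r_k.
\]
The intervals $[b_k(j,i),b_k(j,i)+h_k)$ are disjoint. Those with a given $j$ form the $j$-th \emph{run}, which is contained in
\begin{equation}\label{margin}
[\,jB_k+2e_kh_k,\ (j+1)B_k-2e_kh_k\,].
\end{equation}

\head{The flow}

Let $Y$ be a standard Borel $G$-space. A point $\omega$ of $\cm(Y)$ is a sequence $(s_k,\bx_k)\in[0,h_k)\times Y^{M_k}$, defined for all large $k$, such that for each $k$ there is a pair $(j,i)$ with
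\begin{equation}\label{compat}
s_{k+1}=b_k(j,i)+s_k,\qquad \bx_k=u_{k,j}\bx_{k+1}.
\end{equation}
Each sequence is extended to smaller $k$ as far as \eqref{compat} allows. The points which have a $k$-th term form the \emph{tower} $\cm_k$, and these towers increase to $\cm(Y)$. The entries of $\bx_k$ are the \emph{colors}.

By \eqref{margin}, both $s_k$ and $h_k-s_k$ tend to infinity. We can therefore define a Borel flow by letting $T_t\omega$ be the point with terms $(s_k+t,\bx_k)$ for all large $k$. For $\omega\in\cm_k$, we call $\{T_t\omega:0\le s_k+t<h_k\}$ the \emph{$k$-segment} of $\omega$.

Put $\kappa_k=\prod_{n\ge k}(1+6\ep_n)^{-1}$. Let $\lambda$ be a $G$-invariant probability measure on $Y$. Every letter takes $\lambda^{\otimes M_{k+1}}$ to $\lambda^{\otimes M_k}$. Hence there is a unique probability measure $\widehat\lambda$ on $\cm(Y)$ such that $\widehat\lambda(\cm_k)=\kappa_k$ and, given $\cm_k$, the variables $s_k$ and $\bx_k$ are independent, $s_k$ is uniform and $\bx_k$ has law $\lambda^{\otimes M_k}$. This measure is invariant under the flow.

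\begin{prop}\label{definetti}
The ergodic invariant probability measures on $\cm(Y)$ are exactly the measures $\widehat\lambda$.
\end{prop}

\begin{proof}
Let $\nu$ be an invariant probability measure. Its conditional measures on the $n$-segments are proportional to length. Hence $\nu(\cm_k)=\kappa_k$ and, given $\cm_k$, the variable $s_k$ is uniform and independent of $\bx_k$. For a bounded function $F$, let $\mathsf A_nF$ be its average over the $n$-segments, with $\mathsf A_nF=F$ outside $\cm_n$. By the reverse martingale theorem, $\mathsf A_nF$ converges to the conditional expectation of $F$ on the invariant sets.

Take $F=1_{\cm_k}\varphi_0(s_k)\prod_{l=1}^{M_k}\varphi_l(\bx_k(l))$ with bounded Borel functions $\varphi_l$. Choose uniformly one of the $k$-segments contained in a given $n$-segment. The letters of stages $k,\ldots,n-1$ which lead to it are independent and uniform. So its colors are $\bx_k(l)=g_l\bx_n(\iota(l))$, where $\iota$ is a uniform injection and the $g_l$ are independent of $\iota$ and of each other. Each $g_l$ has law $\mathsf m_k*\cdots*\mathsf m_{n-1}$, where $\mathsf m_k$ denotes the uniform measure on $G_k$. Replacing $\iota$ by a uniform random map causes an error $O(M_k^2/M_n)$. Therefore, on $\cm_n$,
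\begin{equation}\label{average}
\mathsf A_nF=\frac{\kappa_k}{\kappa_n}\Big(\frac1{h_k}\int_0^{h_k}\varphi_0\Big)\prod_{l=1}^{M_k}\mathsf E_n(\varphi_l)+o(1),
\end{equation}
where
\[
\mathsf E_n(\varphi)=\frac1{M_n}\sum_{l=1}^{M_n}\int\varphi(g\bx_n(l))\,d(\mathsf m_k*\cdots*\mathsf m_{n-1})(g).
\]

If $\nu=\widehat\lambda$, then $\mathsf E_n(\varphi)$ is an average of $M_n$ independent bounded variables with mean $\int\varphi\,d\lambda$. So $\mathsf A_nF$ tends to a constant in probability. The functions $F$ span a dense subspace of $L^2$, hence $\widehat\lambda$ is ergodic.

Conversely, let $\nu$ be ergodic. Apply \eqref{average} with all functions but one equal to $1$. We see that, given $\cm_k$, the colors $\bx_k(l)$ have a common law $\lambda_k$, and that $\mathsf E_n(\varphi)\to\int\varphi\,d\lambda_k$. Then \eqref{average} shows that $\bx_k$ has law $\lambda_k^{\otimes M_k}$.

By \eqref{compat}, $\lambda_k=\mathsf m_k*\lambda_{k+1}$. So, for $n\ge k$ and $g\in G$, both $\lambda_k$ and $g\lambda_k$ are averages of measures $g'(\mathsf m_n*\lambda_{n+1})$ with $g'\in D_n\cup gD_n$. By \eqref{folner}, along a subsequence of $n$ all these measures are uniformly close to $\mathsf m_n*\lambda_{n+1}$ in total variation. Hence $g\lambda_k=\lambda_k$. It follows that $\lambda_k=\lambda_{k+1}=:\lambda$ and $\nu=\widehat\lambda$.
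\end{proof}

For $S\in\Act(G)$, realized by Borel automorphisms of $X$, we write $\cm^S$ for the ergodic flow on $(\cm(X),\widehat\mu)$.

\head{Types}

To $x\in X$ we attach the list of the dyadic intervals of length $2^{-k}$ which contain the points $S_gx$, $g\in D_k$. There are $n_k$ possible lists. Let $A_k$ be the set of $M_k$-tuples of lists. The \emph{type} $\tau_k\in A_k$ of a point of $\cm_k$ is the tuple of lists attached to its colors $\bx_k$. Its law $P_k$ is a product measure which depends continuously on $S$.

Since $D_kG_k=D_{k+1}$, each letter $u\in U_k$ induces a map $u:A_{k+1}\to A_k$. This map does not depend on $S$, and it takes $P_{k+1}$ to $P_k$. For $n\ge k$, each color in $\bx_k$ is the image of a color in $\bx_n$ by an element of $D_n$, both determined by $s_n$. So $(s_n,\tau_n)$ determines $\bx_k$ up to $2^{-n}$. Consequently \emph{the sequence $(s_k,\tau_k)$ determines the point}.

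\section{\bf Choice of the spacers, proof of part 1) of Theorem~\ref{main}}\label{mixing}

For each $k_0$, fix a countable $C^1$-dense set of real functions $\varphi\in C_c^\infty(0,h_{k_0})$. A \emph{test function} is a function
\[
F=1_{\cm_{k_0}}\,\varphi'(s_{k_0})\,1_{\{\tau_{k_0}=\tau\}},\qquad\tau\in A_{k_0},
\]
with $\varphi$ in this set. The same formula defines $F$ for all $S$.

The test functions have mean zero and span a dense subspace of the functions of mean zero in $L^2(\widehat\mu)$. Indeed, suppose that $\widetilde F$ is orthogonal to all of them. Then its conditional expectation on $\cm_k$ given $(s_k,\tau_k)$ does not depend on $s_k$. These expectations converge to $\widetilde F$, so $\widetilde F$ is invariant, hence constant.

On $\cm_k$, $k\ge k_0$, we have $F=F_{k,\tau_k}(s_k)$. Here the functions $F_{k,\tau}\in C_c^\infty(0,h_k)$, $\tau\in A_k$, are extended by zero to $\R$ and are defined recursively by
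\begin{equation}\label{recursion}
F_{k+1,\tau}(s)=\sum_{j,i}F_{k,u_{k,j}\tau}\big(s-b_k(j,i)\big).
\end{equation}
The terms of this sum have disjoint supports. Each $F_{k,\tau}$ is the derivative of a function which is supported in $(0,h_k)$ and bounded by $\|\varphi\|_\infty$.

Write the set of test functions as an increasing union of sets $\mathcal E_k$ with $|\mathcal E_k|\le k$, such that the members of $\mathcal E_k$ satisfy $k_0\le k$ and $|\varphi|,|\varphi'|,|\varphi''|\le k$. For $u\in U_k$, let $J_u=\{j:u_{k,j}=u\}$.

\begin{lem}\label{spacers}
Let $k$ be large, and let the spacers of the earlier stages be given. The numbers $c_{k,j}$ and $d_{k,j}$ can be chosen so that
\begin{equation}\label{key}
\Big|\frac1{|J_u|}\sum_{j\in J_u}F_{k+1,\tau}\big(b_k(j,i)+z\big)\Big|\le\ep_k
\end{equation}
for all $F\in\mathcal E_k$, $\tau\in A_{k+1}$, $u\in U_k$, $0\le i<r_k$ and all real $z\notin(0,h_k)$.
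\end{lem}

\begin{proof}
We drop the index $k$ from the parameters. Choose $d_0,\ldots,d_{V-1}$ and $c_0,\ldots,c_{L-1}$ independently and uniformly in $[0,K]$. Fix $F,\tau,u,i,z$. For $j\in J_u$, write
\[
F_{k+1,\tau}(b(j,i)+z)=Y_j+Z_j,
\]
where $Y_j$ is the contribution of the $j$-th run to \eqref{recursion} and $Z_j$ is that of the other runs. Both are bounded by $k$.

Let $\Phi$ be the compactly supported primitive of $F_{k,u\tau}$. Since $\Phi'(z)=0$,
\[
Y_j=\sum_n\Phi'\big(z+n(h+d_j)\big),
\]
where $n=i-i'$ with $0\le i'<r$ and $i'\ne i$. Hence
\[
\mathbb EY_j=\sum_n\frac{\Phi(z+n(h+K))-\Phi(z+nh)}{nK}.
\]
As $\Phi$ is supported in $(0,h)$, each of the two values in the numerator is non-zero for at most one $n$. So $|\mathbb EY_j|\le2k/K$. All residues modulo $V$ are equally frequent in $J_u$. Thus the average of the $Y_j$ is an average of $V$ independent copies of $Y_j$.

Now condition on the $d_j$. We have $Z_j=\Phi_j'(b(j,i)+z)$, where $\Phi_j$ is bounded by $k$ and does not depend on $c_j$. Integrating in $c_j$ gives $|\mathbb EZ_j|\le2k/K$. By \eqref{margin}, $Z_j$ depends only on $c_j$, $c_{j+p}$ and $c_{j+p+1}$, where $p=\lfloor z/B\rfloor$. So the average of the $Z_j$ depends on at most $3|J_u|$ variables, and each of them changes it by at most $6k/|J_u|$. Note that $|J_u|\ge V$ and $4k/K\le\ep/4$.

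Applying \eqref{mcd} to both averages, we find that the left side of \eqref{key} exceeds $3\ep/4$ with probability at most
\[
4\exp\big(-\ep^2V/(1000k^2)\big).
\]
This left side is $k$-Lipschitz in $z$ and vanishes for $|z|\ge h_{k+1}$. It is thus enough to consider an $\ep/(4k)$-net of values of $z$. For large $k$ this leaves at most $h_{k+1}^3$ choices of $F,\tau,u,i,z$. We also have $\ep^2/k^2\ge(\log h_{k+1})^{-1/2}$. By \eqref{growth}, the total probability of failure is less than $1$.
\end{proof}

We fix the spacers inductively by this lemma, choosing them arbitrarily for the first few $k$. They do not depend on $S$.

\begin{prop}\label{decay}
For any test functions $F$ and $F'$, there is a bounded Borel function $\Delta$, with $\Delta(t)\to0$ as $|t|\to\infty$, such that
\[
\frac1{h_k}\Big|\int F_{k,\tau}(s+t)\,F'_{k,\tau'}(s)\,ds\Big|\le\Delta(t)
\]
for all $t$, all $k$ for which the left side is defined, and all $\tau,\tau'\in A_k$.
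\end{prop}

\begin{proof}
Let $\Delta_k(t)$ be the maximum of the left side over $\tau$ and $\tau'$. It is bounded by $\|F\|_\infty\|F'\|_\infty$, the norms being those of the corresponding functions $\varphi'$, and it vanishes if $h_k\le|t|$. By \eqref{recursion}, the integral at stage $k+1$ equals
\[
\sum_{u\in U_k}\ \sum_{0\le i<r_k}\ \int_0^{h_k}F'_{k,u\tau'}(s)\sum_{j\in J_u}F_{k+1,\tau}\big(b_k(j,i)+s+t\big)\,ds.
\]
If $s+t\in(0,h_k)$, every term of the inner sum equals $F_{k,u\tau}(s+t)$. For the other $s$ we use \eqref{key}. Since $L_kr_kh_k\le h_{k+1}$, we get, for large $k$,
\[
\Delta_{k+1}(t)\le\Delta_k(t)+\ep_k\|F'\|_\infty .
\]
For large $|t|$ we may therefore take $\Delta(t)=\|F'\|_\infty\sum_{k:\,h_{k+1}>|t|}\ep_k$.
\end{proof}

\head{Proof of part 1) for the flows $\cm^S$}

Given $t$ and test functions $F,F'$, take $k$ so large that $s_k+t\in[0,h_k)$ wherever $F'\neq0$. Then
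\[
\int (F\circ T_t)\,F'\,d\widehat\mu=\kappa_k\sum_{\tau\in A_k}\frac{P_k(\tau)}{h_k}\int F_{k,\tau}(s+t)F'_{k,\tau}(s)\,ds,
\]
which is at most $\Delta(t)$ in absolute value. Mixing follows by density. \qed

\section{\bf Joinings and centralizer, proof of part 2) of Theorem~\ref{main}}\label{joinings}

Let $G$ act on $X\times X$ by $S\times S'$. We identify $\cm(X\times X)$ with the set of pairs $(\omega,\omega')$ such that $s_k=s_k'$ for all large $k$. If $\lambda$ is a joining of $S$ and $S'$, then $\widehat\lambda$ is an ergodic joining of $\cm^S$ and $\cm^{S'}$, by Proposition~\ref{definetti}.

\begin{prop}\label{dichotomy}
Every ergodic joining $\nu$ of $\cm^S$ and $\cm^{S'}$ is either the product measure or of the form $(Id\times T_t)_*\widehat\lambda$, with $t\in\R$ and $\lambda$ a joining of $S$ and $S'$.
\end{prop}

\begin{proof}
For a pair $(\omega,\omega')$ and large $k$, let $\gamma_k=s_k'-s_k$. Suppose that $|\gamma_k|\le t_0$ for infinitely many $k$. Choose $k_1$ such that, for $k\ge k_1$, both points have a $k$-th term and $s_k$ is at distance more than $t_0$ from $0$ and $h_k$. If $k\ge k_1$ and $|\gamma_{k+1}|\le t_0$, then $s_{k+1}$ and $s'_{k+1}$ lie in the same interval $[b_k(j,i),b_k(j,i)+h_k)$, so $\gamma_k=\gamma_{k+1}$. Descending from arbitrarily large $k$, we see that $\gamma_k$ is constant for $k\ge k_1$.

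Thus either $\gamma_k$ is eventually constant or $|\gamma_k|\to\infty$. This alternative and the eventual value are invariant under the diagonal flow. By ergodicity there are two cases.

Suppose first that $\gamma_k$ is almost surely eventually equal to a fixed $t$. Then $(Id\times T_{-t})_*\nu$ is an ergodic measure on $\cm(X\times X)$. By Proposition~\ref{definetti} it equals some $\widehat\lambda$, and both marginals of $\lambda$ equal $\mu$.

Suppose now that $|\gamma_k|\to\infty$ almost surely. Let $F,F'$ be test functions and let $k$ be large, so that $F'(\omega)F(\omega')$ vanishes outside $\cm_k\times\cm_k$. On this set, condition on $(\gamma_k,\tau_k,\tau_k')$. By the invariance of $\nu$, the variable $s_k$ is then uniform on the interval
\[
\{s\in[0,h_k):s+\gamma_k\in[0,h_k)\},
\]
whose length is $h_k-|\gamma_k|$. Fix $0<\vartheta<1$. If $|\gamma_k|\le(1-\vartheta)h_k$, Proposition~\ref{decay} bounds the conditional expectation of $F'(\omega)F(\omega')$ by $\Delta(\gamma_k)/\vartheta$. Otherwise $s_k$ is within $\vartheta h_k$ of $0$ or $h_k$, and this has probability at most $2\vartheta$. Hence
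\[
\Big|\int F'(\omega)F(\omega')\,d\nu\Big|\le\frac1\vartheta\int_{\cm_k\times\cm_k}\Delta(\gamma_k)\,d\nu+2\vartheta\|F\|_\infty\|F'\|_\infty .
\]
Let $k\to\infty$ and then $\vartheta\to0$. The integral on the left vanishes, so $\nu$ is the product measure.
\end{proof}

\head{Proof of 2a) and 2b) for the flows $\cm^S$}

The product measure is ergodic by part 1). The pair $(t,\lambda)$ is determined by the joining: $t$ is the eventual value of $\gamma_k$, and $\lambda$ is the law of $(\bx_0,\bx_0')$ under $\widehat\lambda$, given $\cm_0$.

If $\lambda$ is the graph of a factor map $\Phi$, then $\widehat\lambda$ is the graph of the map $\widehat\Phi$ which applies $\Phi$ to all colors. Conversely, consider $\widehat\lambda$ on $\cm_0$. For each $k$, the pair $(\bx_0,\bx_0')$ is the image of one of the independent pairs $(\bx_k(l),\bx_k'(l))$ by an element of $G$, both determined by $s_k$. As $\lambda$ is invariant, the conditional law of $\bx_0'$ given $(s_k,\bx_k)$ is $\lambda(\cdot\mid\bx_0)$. Letting $k\to\infty$, this is also its conditional law given $\omega$. So if $\omega'$ is a function of $\omega$, then $\lambda$ is a graph. The same holds with the two coordinates exchanged, which proves 2a).

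It follows that the isomorphisms from $\cm^S$ to $\cm^{S'}$ are exactly the maps $T_t\circ\widehat\Phi$, where $\Phi$ is an isomorphism from $S$ to $S'$. For $S=S'$, the map $(t,\Phi)\mapsto T_t\circ\widehat\Phi$ is a continuous bijective homomorphism of Polish groups, hence a homeomorphism. \qed

\head{Proof of 2c) for the flows $\cm^S$}

The space $(X\times X,\lambda)$ is non-atomic, so the action on it is isomorphic to an element of $\Act(G)$. By part 1), $\widehat\lambda$ is mixing. Hence all ergodic joinings of the flows are mixing, and so they are ergodic for the time-one maps.

Conversely, let $\nu$ be an ergodic joining of the time-one maps. Then $\bar\nu=\int_0^1(T_t\times T_t)_*\nu\,dt$ is an ergodic joining of the flows, so it is ergodic for the time-one maps. By extremality $(T_t\times T_t)_*\nu=\bar\nu$ for almost every $t$, whence $\nu=\bar\nu$. \qed

\section{\bf Special representation over a rotation}\label{special}

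We fix $S$. The constants in $O(\cdot)$ and $\asymp$ do not depend on the stage.

\subsection{\bf A common subsequence}

In a $(k+1)$-segment of type $\tau$, the successive runs have the types $u_{k,j}\tau$. The next lemma says that, for most $\tau$, this word nearly contains one fixed word.

\begin{lem}\label{common}
There are a word $(w_k(m))_{0\le m<N_k}$ in the alphabet $A_k$ and, for each $\tau\in A_{k+1}$, a strictly increasing map $j_\tau:\{0,\ldots,N_k-1\}\to\{0,\ldots,L_k-1\}$, such that $j_\tau(m)\equiv m$ modulo $V_k$ and
\begin{equation}\label{mismatch}
\sum_{\tau\in A_{k+1}}P_{k+1}(\tau)\,\#\{m:u_{k,j_\tau(m)}\tau\ne w_k(m)\}\le\ep_kL_k.
\end{equation}
These data depend on $S$ in a Borel way. The distribution of the letters of $w_k$ is within $2\ep_k$ of $P_k$ in total variation.
\end{lem}

\begin{proof}
For $\tau,\tau^*\in A_{k+1}$, choose a permutation $\sigma$ which minimizes the size of
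\[
E=\{l\le M_{k+1}:\tau(\sigma(l))\ne\tau^*(l)\}.
\]
Then $|E|/M_{k+1}$ is half the $\ell^1$ distance between the empirical distributions of $\tau$ and $\tau^*$. If $\tau$ and $\tau^*$ are independent with law $P_{k+1}$, the Cauchy--Schwarz inequality bounds its expectation by $(n_{k+1}/M_{k+1})^{1/2}=\ep_k/M_k$. Fix the first $\tau^*$, in some ordering of $A_{k+1}$, for which this bound holds on average over $\tau$. This is the only choice that depends on $S$.

Put $w_k(m)=v_{k,m}\tau^*$. Given $\tau$, with its permutation $\sigma$, embed $\sigma\bv_k$ in $\bu_k$. Repeating the letters $V_k$ times gives a map $j_\tau$ with $u_{k,j_\tau(m)}=\sigma v_{k,m}$ and $j_\tau(m)\equiv m$ modulo $V_k$. We have $(\sigma v_{k,m})\tau=v_{k,m}\tau^*$ unless the range of the injection of $v_{k,m}$ meets $E$. Now $\bv_k$ is a subsequence of $\bu_k$, in which all letters are equally frequent. So there are at most $L_kM_k|E|/M_{k+1}$ exceptional $m$. This gives \eqref{mismatch}.

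Finally, if $\tau$ has law $P_{k+1}$ and $j$ is uniform, then $u_{k,j}\tau$ has law $P_k$. With probability at least $1-2\ep_k$ we have $j=j_\tau(m)$ and $u_{k,j}\tau=w_k(m)$ for some $m$. Each $m$ is obtained in this way with probability at most $1/N_k$. The last assertion follows.
\end{proof}

\subsection{\bf The rotation and the roof function}

Let $\alpha$ have the partial quotients
\[
a_{k+1}=N_k(r_k+e_k)+e_k .
\]
It does not depend on $S$. Fix a stage $k$. We write $r,e,N$ for $r_k,e_k,N_k$, and we put $h_{-1}=0$.

For $0\le m\le N$, the $e$ columns starting from column $m(r+e)$ form the $m$-th \emph{waiting zone}. Its \emph{central column} is $i_m=m(r+e)+e/2$. For $m<N$, the next $r$ columns form the $m$-th \emph{working zone}, and the two zones together form the $m$-th \emph{strip}. The last waiting zone and the remainder are added to the last strip.

Define $\tilde\tau_k$ on the large tower by $\tilde\tau_k=w_k(m)$ on the $m$-th strip. It is a function of $y_k$. By Lemma~\ref{common},
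\begin{equation}\label{law}
\text{the law of $\tilde\tau_k$, for uniform $y_k$, is within $O(\ep_k)$ of $P_k$.}
\end{equation}

\head{Delays}

For $\tau\in A_{k+1}$ we assign a delay $t_\tau(i)$ to each column $i$. It is $d_{k,m}$ if $i_m<i<i_{m+1}$, and it is $0$ if $i<i_0$ or $i>i_N$. Put
\[
\Theta_\tau(i)=h_{k-1}+ih_k+\sum_{i'\le i}t_\tau(i').
\]
The delays of the $N+1$ central columns are determined successively by
\begin{equation}\label{delays}
\Theta_\tau(m(r+e)+e)=b_k(j_\tau(m),0)\ \ (m<N),\qquad \Theta_\tau(a_{k+1})=h_{k+1}.
\end{equation}
As $d_{k,j_\tau(m)}=d_{k,m}$, it follows that
\begin{equation}\label{timing}
\Theta_\tau(m(r+e)+e+i)=b_k(j_\tau(m),i),\qquad m<N,\ 0\le i<r.
\end{equation}

The central delays are at least $eh_k$. Indeed,
\[
t_\tau(i_0)\ge3eh_k-(e+1)h_k-eK_k\ge eh_k.
\]
From one condition in \eqref{delays} to the next, the column increases by $r+e$ and the right side by at least $B_k-3eh_k-K_k$. So for $m\ge1$,
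\[
t_\tau(i_m)\ge B_k-3eh_k-(r+e)(h_k+K_k)=2eh_k-(r+e)K_k\ge eh_k.
\]
Since $N\ge(1-\ep_k)L_k$, the sum of all the delays satisfies
\begin{equation}\label{total}
0\le h_{k+1}-a_{k+1}h_k-h_{k-1}\le7\ep_kh_{k+1}.
\end{equation}
By induction this gives
\begin{equation}\label{hq}
h_k\asymp q_k\asymp1/\theta_{k-1}.
\end{equation}

\head{The functions $f_k$}

Let $I_0=\T$, and let $I_{k+1}$ be the part of $I_k$ in the central column $i_0$ of stage $k$. Then $I_k$ is a level of the large tower of stage $k$. These intervals shrink to a point $x_*$. We define a smooth function $f_k\ge0$, supported inside $I_k$, in terms of the coordinate $y=y_k$. It will realize the delays. Part of each central delay is spread over nested bumps, which will be needed for smoothness.

Fix a smooth function $\psi$ on $\R$ which is positive on $(-2,2)$, vanishes elsewhere and satisfies $\sum_{i\in\Z}\psi(\cdot+i)=1$. Choose $l_k$ with $e/16<2^{l_k}\le e/8$. For $0\le n\le l_k$ put
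\[
\delta_{k,n}=2^{l_k-n}\theta_k,\qquad \beta_{k,n}=c\,eh_k2^{-\sqrt n},\qquad \beta_k=\sum_{n\le l_k}\beta_{k,n},
\]
where $1/c=\sum_{n\ge0}2^{-\sqrt n}$. Thus $\beta_k\le eh_k$. Let
\[
f_{k,n}(y)=\beta_{k,n}2^{n-l_k}\sum_{m=0}^N\psi\Big(\frac{y-(i_m+\frac12)\theta_k}{\delta_{k,n}}\Big).
\]
The $m$-th bump is supported inside the $m$-th waiting zone. Its sum over any progression $y+\theta_k\Z$ is exactly $\beta_{k,n}$.

Next define a step function $f_k^0$ on $I_k$. On column $i$ it equals $t_\tau(i)$, minus $\beta_k$ if $i$ is central, where $\tau=\tilde\tau_{k+1}$ is evaluated at the same point. On the remainder it vanishes. Then $0\le f_k^0\le h_{k+1}$. Let $f_k^*$ be the convolution of $f_k^0$ with a fixed smooth probability density, rescaled to have its support in $[-\eta_k,\eta_k]$, where $\eta_k=\ep_k\theta_k/L_{k+1}$. Finally set
\[
f_k=f_k^*+\sum_{n\le l_k}f_{k,n},\qquad f_{<k}=h_0+\sum_{k'<k}f_{k'},\qquad f=h_0+\sum_{k\ge0}f_k.
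\]

By the last condition in \eqref{delays}, the sum of $f_k^0$ over a progression $y+\theta_k\Z$ does not depend on $y$. Convolution preserves this sum. So the sum of $f_k$ over every such progression is $h_{k+1}-a_{k+1}h_k-h_{k-1}$. Moreover, $f_k$ vanishes on the remainder and on the small tower of stage $k$. By induction we get:
\begin{equation}\label{sums}
\begin{gathered}
\text{at stage $k$, the sum of $f_{<k}$ along any orbit crossing the large tower}\\
\text{is $h_k$, and along any orbit crossing the small tower it is $h_{k-1}$.}
\end{gathered}
\end{equation}
By \eqref{total} and \eqref{hq},
\begin{equation}\label{mass}
\int f_k=O(\ep_k),\qquad\int f_{k,n}=O(\ep_k2^{-\sqrt n}).
\end{equation}
In particular $f$ is integrable. It is $C^\infty$ outside $x_*$.

\subsection{\bf The isomorphism}

\begin{prop}\label{iso}
The special flow $R_\alpha^f$ is isomorphic to $\cm^S$.
\end{prop}

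\begin{proof}
Let $\Omega_k$ be the set of points $p=(x,t)$ with $x$ in the large tower of stage $k$ and $0\le t<f_{<k}(x)$. Let $\tilde s_k(p)$ be $t$ plus the sum of $f_{<k}$ over the points of the orbit of $x$ which lie below $x$ in this tower. By \eqref{sums}, $(y_k,\tilde s_k)$ is an area-preserving bijection from $\Omega_k$ onto $[0,\theta_{k-1})\times[0,h_k)$. The rest of the phase space has area
\[
\theta_kh_{k-1}+\sum_{k'\ge k}\int f_{k'}=O(\ep_k).
\]
Put $\pi_k=(\tilde s_k,\tilde\tau_k)$ on $\Omega_k$.

For $k\ge1$, call $p\in\Omega_k$ \emph{$k$-good} if the following hold.
\begin{enumerate}
\item[(a)] $x$ lies in a working column $m(r+e)+e+i$, on a level above $I_k$.
\item[(b)] $y_{k+1}$ is at distance more than $\eta_k$ from the endpoints of the strips of stage $k+1$.
\item[(c)] $u_{k,j_\tau(m)}\tau=w_k(m)$, where $\tau=\tilde\tau_{k+1}(p)$.
\end{enumerate}
The working columns fill all but a proportion $O(\ep_k)$ of $\Omega_k$. Since $I_k$ lies in the first waiting zone of stage $k-1$, \eqref{total} gives $\tilde s_k=O(\ep_{k-1}h_k)$ on and below $I_k$. Condition (b) fails on a proportion $O(N_{k+1}\eta_k/\theta_k)=O(\ep_k)$. On the working columns, $m$ and $y_{k+1}$ are independent and uniform. So (c) fails on a proportion $O(\ep_k)$, by \eqref{mismatch} and by \eqref{law} at stage $k+1$. Altogether, the points which are not $k$-good have area $O(\ep_{k-1})$.

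Let $p$ be $k$-good. Since the bottom of the large tower of stage $k+1$, the orbit of $x$ has crossed the small tower of stage $k$ and the preceding columns. By (a), it has also crossed $I_k$ in its own column. By (b), $f_k^*=f_k^0$ at all these visits to $I_k$. Each bump met so far has been crossed completely. Hence, by \eqref{sums} and \eqref{timing},
\begin{equation}\label{consistent}
\tilde s_{k+1}=\Theta_\tau(m(r+e)+e+i)+\tilde s_k=b_k(j_\tau(m),i)+\tilde s_k.
\end{equation}
By (c), $\tilde\tau_k=u_{k,j_\tau(m)}\tilde\tau_{k+1}$. Thus $\pi_k(p)$ and $\pi_{k+1}(p)$ are related as in \eqref{compat}.

By the Borel--Cantelli lemma, almost every $p$ is $k$-good for all large $k$. For such $p$, the sequence $(\pi_k(p))$ defines a point $\pi(p)$ in the space of compatible sequences of positions and types. We identify $\cm^S$ with this space, as allowed by the end of Section~\ref{constr}.

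The $k$-th term of $\pi(p)$ equals $\pi_k(p)$ outside a set of area $O(\ep_{k-1})$. By \eqref{law}, its law for the normalized area is within $O(\ep_{k-1})$ of the law of $(s_k,\tau_k)$ under $\widehat\mu$. The $k$-th term determines the earlier ones, so letting $k\to\infty$ shows that $\pi$ is measure-preserving.

On $\Omega_k$ the special flow translates $\tilde s_k$ and fixes $y_k$, except when it reaches the top of the tower or the graph of $f_{<k}$ over $I_k$. So, for fixed $t$, its time $t$ map adds $t$ to the first coordinate of $\pi_k$ outside a set of area $O(\ep_k+|t|\theta_{k-1})$. These areas are summable, hence $\pi$ intertwines the flows.

Finally, let $p$ and $p'$ be $k$-good for all large $k$, with $\pi(p)=\pi(p')$. By \eqref{consistent}, $\pi_{k+1}$ determines $\tau$, $j_\tau(m)$ and $i$, and thus the column. So $p$ and $p'$ lie in the same column at all large stages. By \eqref{yk}, $|y_k(p)-y_k(p')|$ is then independent of $k$, and it is at most $\theta_{k-1}$, so it vanishes. As $\tilde s_k(p)=\tilde s_k(p')$, we get $p=p'$. Thus $\pi$ is injective on a set of full measure, and it is an isomorphism.
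\end{proof}

\section{\bf Smooth realization, end of the proof of Theorem~\ref{main}}\label{smooth}

\begin{lem}\label{smoothing}
Let $\chi_n\ge0$ be smooth functions of integral $1$ supported in $[-\frac14,\frac14]$, and let $g_n\ge0$ be smooth functions on $\T$. Put
\[
\rho(\xi,x)=h_0+\sum_n\chi_n(\xi)g_n(x),\qquad(\xi,x)\in[-\tfrac12,\tfrac12]\times\T.
\]
Assume the following.
\begin{enumerate}
\item[(i)] $\sum_n\|\chi_n\|_{C^i}\int g_n<\infty$ for every $i$.
\item[(ii)] The sum defining $\rho$ is locally finite outside a point $p_*$.
\item[(iii)] There is a positive function $\delta$ such that, as $p\to p_*$, we have $\delta(p)\to0$ and, for all $i,j\ge0$,
\[
\rho(p)\ge\delta(p)^{-1+o(1)},\qquad|\partial_\xi^i\partial_x^j\rho(p)|\le\delta(p)^{-1-j-o(1)}.
\]
\end{enumerate}
Then the special flow over $R_\alpha$ under $h_0+\sum_ng_n$ is isomorphic to a smooth flow on $\T^2$ with exactly one fixed point.
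\end{lem}

\begin{proof}
For $x\in\R$ let $W(\xi,x)=\int_0^x\rho(\xi,x')\,dx'$. By (i), $W$ and all the derivatives $\partial_\xi^iW$ are continuous. By (ii), $W$ is smooth outside the lifts of $p_*$. Let $\zeta\mapsto H(\xi,\zeta)$ be the inverse of the homeomorphism $x\mapsto W(\xi,x)$. The function $H$ is continuous. It is smooth, with $\partial_\zeta H=1/\rho>0$, outside the points which correspond to $p_*$.

In the coordinates $(\xi,x)$, the two partial derivatives of the $(\xi,\zeta)$-plane are $\partial_\xi-\rho^{-1}(\partial_\xi W)\partial_x$ and $\rho^{-1}\partial_x$. By induction, every derivative of $H$ of positive order is a linear combination of terms
\[
\rho^{-n}\prod_l\partial_\xi^{i_l}\partial_x^{j_l}W\qquad\text{with}\qquad\sum_lj_l=n-1.
\]
Near $p_*$, a factor with $j_l=0$ is bounded, and a factor with $j_l\ge1$ is at most $\delta^{-j_l-o(1)}$ by (iii). So each term is at most $\delta^{1-o(1)}$ and tends to $0$. Therefore $H$ is $C^\infty$ everywhere, and its critical points are those which correspond to $p_*$.

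The vector field $(\partial_\zeta H,-\partial_\xi H)$ preserves $x=H$ and the area $d\xi\,d\zeta=\rho\,d\xi\,dx$. It satisfies $\dot\xi=1/\rho$. So every orbit which avoids the critical points goes from $\xi=-\frac12$ to $\xi=\frac12$ in time
\[
\int\rho(\xi,x)\,d\xi=h_0+\sum_ng_n(x).
\]
Let $w(\xi)=W(\xi,1)$. The map $(\xi,\zeta)\mapsto(\xi,\zeta+w(\xi))$ preserves the area and adds $1$ to $H$, so it preserves the vector field. Take the quotient by this map, and glue $(\frac12,\zeta)$ to $(-\frac12,\zeta+h_0\alpha)$. We obtain a flow with one fixed point, which is isomorphic to the special flow.

With $A=\int w$, the coordinates
\[
\xi'=\frac1A\int_{-1/2}^\xi w,\qquad\zeta'=\frac\zeta{w(\xi)}+\alpha\xi'
\]
have constant Jacobian and identify the resulting surface with $\R^2/\Z^2$. Near the circle $\xi'=0$ the vector field is the constant $A^{-1}(1,\alpha)$, so it is smooth on $\T^2$.
\end{proof}

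\head{Proof of part 3)}

Put $\ell_{k,n}=2^{-k-3}(1+\frac1{n+1})$. As $n$ increases, these numbers decrease from $\ell_{k,0}\le\frac14$ to the limit $\ell_{k+1,0}$. Choose smooth functions $\chi_{k,n}\ge0$ of integral $1$ with support $[-\ell_{k,n},\ell_{k,n}]$, such that
\[
\chi_{k,n}\ge1\ \text{ on }[-\ell_{k,n+1},\ell_{k,n+1}],\qquad\|\chi_{k,n}\|_{C^i}\le C_i\big(2^k(n+1)^2\big)^{i+1}.
\]
We apply Lemma~\ref{smoothing} to
\[
\rho=h_0+\sum_{k\ge0}\Big(\chi_{k+1,0}f_k^*+\sum_{n\le l_k}\chi_{k,n}f_{k,n}\Big).
\]
Condition (i) follows from \eqref{mass}. The terms of the stages $\ge k$ are supported in the rectangle $Q_k=[-\ell_{k,0},\ell_{k,0}]\times\overline{I_k}$. These rectangles shrink to $p_*=(0,x_*)$, which gives (ii).

It remains to check (iii). Below, $o(1)$ tends to $0$ as $k\to\infty$, uniformly in $n$. By \eqref{growth} and \eqref{hq},
\[
\delta_{k,n}\asymp\frac{2^{-n}\ep_k}{L_kh_k}=2^{-n}h_k^{-1-o(1)},\qquad \eta_k=\theta_k^{1+o(1)}.
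\]
Moreover, $\delta_{k,l_k}=\theta_k$ and $\theta_k\ge\delta_{k+1,0}=\theta_k^{1+o(1)}$. The bumps of $f_{k,n}$ have width $4\delta_{k,n}$ and height
\[
\beta_{k,n}2^{n-l_k}\asymp h_k2^{n-\sqrt n}=\delta_{k,n}^{-1+o(1)}.
\]
Let $Q_{k,n}$ be the support of $\chi_{k,n}f_{k,n}$. As $\psi$ is bounded below on $[-1,1]$, we have the following facts.
\begin{enumerate}
\item[(A)] $\chi_{k,n}f_{k,n}\ge\delta_{k,n}^{-1+o(1)}$ on $Q_{k,n+1}$ if $n<l_k$, and on $Q_{k+1}$ if $n=l_k$.
\item[(B)] $|\partial_\xi^i\partial_x^j(\chi_{k,n}f_{k,n})|\le\delta_{k,n}^{-1-j-o(1)}$.
\item[(C)] $|\partial_\xi^i\partial_x^j(\chi_{k+1,0}f_k^*)|\le\theta_k^{-1-j-o(1)}$. Outside $Q_{k,l_k}$ this term is locally independent of $x$, and its derivatives in $\xi$ are at most $h_k^{o(1)}$.
\end{enumerate}
For the last assertion of (C), note that $f_k^*$ is locally constant and at most $K_k$ outside the $\eta_k$-neighborhood of the central columns.

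Let $p\in Q_k\setminus Q_{k+1}$. Let $n$ be the largest index with $p\in Q_{k,n}$, or $n=0$ if there is none, and put $\delta(p)=\delta_{k,n}$. The lower bound in (iii) follows from (A), applied to $(k,n-1)$ if $n\ge1$ and to $(k-1,l_{k-1})$ if $n=0$.

The only terms which can be non-zero near $p$ are those of the stages before $k$, the terms $\chi_{k,n'}f_{k,n'}$ with $n'\le n$, and $\chi_{k+1,0}f_k^*$. There are $O(\log(1/\delta(p)))$ of them. By (B) and (C), the required upper bound holds for each of them, uniformly. For the last one, we use that $\delta(p)=\theta_k$ if $p\in Q_{k,l_k}$. This proves (iii).

Let $\ct^S$ be the smooth flow given by Lemma~\ref{smoothing}. It is isomorphic to $R_\alpha^f$, hence to $\cm^S$ by Proposition~\ref{iso}. So it has the properties 1) and 2), as well as 3).

The actions $S$ enter the construction only through the choices made in Lemma~\ref{common}. Each of these takes finitely many values and is Borel in $S$. The functions $W$ and $H$ depend continuously, for locally uniform convergence, on the sequence of these choices. So the value of the vector field at each point is a Borel function of $S$. Evaluations at points generate the Borel structure of the space of $C^\infty$ vector fields, hence $S\mapsto\ct^S$ is Borel. Theorem~\ref{main} is proved. \qed

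\section{\bf Proof of the corollaries}\label{cors}

\head{Proof of Corollary~\ref{groups}}

Part a) is Theorem~\ref{main} for $G=\Z$. The group $\Aut(X,\mu)$ is the centralizer of the identity. Part b) follows from Theorem~\ref{main} and Proposition~\ref{lcsc} of the Appendix. \qed

\head{Proof of Corollary~\ref{class}}

Theorem~\ref{main} for $G=\Z$ reduces isomorphism of automorphisms to isomorphism of mixing smooth flows.

For the converse, fix an isomorphism between $\T^2$ with Lebesgue measure and $(X,\mu)$. Restricting a smooth flow to rational times gives an element $S\in\Act(\Q)$, which depends continuously on the flow. Two flows are isomorphic if and only if these restrictions are. Apply Theorem~\ref{main} for $G=\Q$ and take the time-one map of $\ct^S$. This map is ergodic, and by 2b) and 2c) we have obtained a Borel reduction.

The last assertion follows because isomorphism of ergodic automorphisms is not Borel \cite{FRW} and is not Borel reducible to isomorphism of countable structures \cite{Hj,FW1}. \qed

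\section{\bf Questions}

{\bf Question 1.} Our fixed point is flat. If an ergodic area-preserving flow on $\T^2$ is real-analytic, is its essential centralizer virtually Abelian? Is isomorphism of such flows a Borel relation?

{\bf Question 2.} Our rotation number is Liouville. Which groups are essential centralizers of smooth flows whose rotation number is Diophantine?

{\bf Question 3.} Is every closed subgroup of $\Aut(X,\mu)$ the essential centralizer of a mixing smooth flow on $\T^2$?

{\bf Question 4.} Is the liftable centralizer of the special flows of Section~\ref{special} always trivial?

\section{\bf Appendix. Locally compact groups as centralizers}

\begin{prop}\label{lcsc}
For every locally compact second countable group $\Gamma$, there are a countable metabelian group $G$ and $S\in\Act(G)$ such that $C(S)\simeq\Gamma$ as topological groups.
\end{prop}

\begin{proof}
Let $Z$ be the space of configurations of the Poisson process on $\Gamma\times\R$ whose intensity is the product of left Haar measure and Lebesgue measure. Almost surely, distinct points of a configuration have distinct real coordinates. The group $\Gamma$ acts on $Z$ by left translations, and this action is almost everywhere free. It commutes with the translation $\mathsf R$ by $1$ in the real coordinate, which is ergodic.

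Give the points of $z\in Z$ independent uniform marks in $\Z/3\Z$. The marked configurations $(z,y)$, $y\in(\Z/3\Z)^z$, form a non-atomic standard probability space, which we identify with $(X,\mu)$. Both $\Gamma$ and $\mathsf R$ act on it.

For a point $p=(\gamma,t)$ of $z$, let $v(z,p)=(\gamma^{-1}z,t)\in Z\times\R$. This does not change when $\Gamma$ translates $z$ and $p$ together. Choose a countable algebra of Borel subsets of $Z\times\R$ which separates points and is invariant under $(z,t)\mapsto(\mathsf Rz,t+1)$. Let $\mathcal C$ be the countable group of functions $Z\times\R\to\Z/3\Z$ whose level sets belong to this algebra. A function $\psi\in\mathcal C$ acts by
\[
(z,y)\mapsto(z,y+\psi_z),\qquad\psi_z(p)=\psi(v(z,p)).
\]
These maps, $\mathsf R$ and the map $(z,y)\mapsto(z,-y)$ define an action $S$ of the metabelian group $G=\mathcal C\rtimes(\Z\times\Z/2\Z)$. It commutes with $\Gamma$.

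Let $\Phi\in C(S)$. For almost every $z$ the points $v(z,p)$ are distinct, so the $\psi_z$ form a dense subgroup of the compact group $(\Z/3\Z)^z$. Hence the $\mathcal C$-invariant functions are the functions of $z$, and $\Phi(z,y)=(\Phi_0z,\Phi_zy)$ with
\[
\Phi_z(y+\psi_z)=\Phi_zy+\psi_{\Phi_0z}.
\]
Fix a point $p'$ of $\Phi_0z$. The function $y\mapsto\exp(2\pi i(\Phi_zy)(p')/3)$ is an eigenfunction for the translations by a dense subgroup, so it is a multiple of a character. Thus there are coefficients $n_p\in\Z/3\Z$, all but finitely many of them zero, such that
\[
\psi(v(\Phi_0z,p'))=\sum_{p\in z}n_p\,\psi(v(z,p))\qquad\text{for all }\psi\in\mathcal C.
\]
A function in $\mathcal C$ can take arbitrary values on a finite set. Hence $v(\Phi_0z,p')=v(z,p)$ for some $p$. So $\Phi_0z=c(z)z$, where $c(z)\in\Gamma$ is unique and measurable in $z$.

As $\Phi_0$ commutes with $\mathsf R$, the function $c$ is $\mathsf R$-invariant, hence constant. After composing $\Phi$ with $c^{-1}$, we may assume that $\Phi_0=Id$. Then $\Phi_zy-y$ is invariant under a dense subgroup of translations, so it does not depend on $y$. Since $\Phi$ commutes with $y\mapsto-y$, this difference is $0$.

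Thus the natural homomorphism $\Gamma\to C(S)$ is bijective. It is continuous, hence a homeomorphism.
\end{proof}

\end{document}
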